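\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\vn}{VN}
\DeclareMathOperator{\Bim}{Bim}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\dist}{dist}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\du}[2]{\left\langle #1,#2\right\rangle}

\begin{document}

\title[Complemented ideals]{Complemented ideals of $A(G)$ and the homology of their null sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the complemented closed ideals of the Fourier algebra
$A(G)=L^1(\widehat G)$ of an arbitrary locally compact abelian group $G$.
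An ideal is complemented precisely when its null set lies in the coset ring and
certain finite simplicial complexes, which record how the cosets approach one
another at infinity, are rationally acyclic. For $G=\bb R^d$, the second condition
means that the null set is uniformly locally acyclic. The same criterion describes
the completely complemented ideals when $G$ is a metrisable amenable group with
small invariant neighbourhoods. We also decide when the masa-bimodules attached
to an ideal are complemented.
\end{abstract}

\maketitle

\section{Introduction}\label{s_intro}

Let $A(G)$ be the Fourier algebra of a locally compact group $G$. A closed ideal
$J\subseteq A(G)$ gives rise to three other spaces: its annihilator $J^\perp$ in
the group von Neumann algebra $\vn(G)$, the weak* closed masa-bimodule
$\Bim(J^\perp)$ which $J^\perp$ generates in $\cl B(L^2(G))$, and a bimodule
$\Sat(J)$ of trace class kernels. M. Anoussis, A. Katavolos and I. G. Todorov
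\cite{akt} proved, for second countable $G$, that $\Sat(J)^\perp=\Bim(J^\perp)$,
and used this to pass between ideal theory and operator theory. Here we ask when
these four spaces are complemented. If $G$ is abelian then
$A(G)=L^1(\widehat G)$, and the question about $J$ itself is the classical
\emph{complemented ideal problem}: which closed translation invariant subspaces
of $L^1(\widehat G)$ are ranges of bounded projections?

The problem goes back to D. J. Newman \cite{new}, who showed that $H^1$ is not
complemented in $L^1(\bb T)$, and to W. Rudin \cite{rud}, who solved it for
discrete $G$. H. P. Rosenthal \cite{ros} proved that the null set of a complemented
ideal always lies in the ring of sets generated by the cosets in $G$, and
J. E. Gilbert \cite{gil} that this condition is equivalent to the complementation
of $J^\perp$. It does not suffice for the complementation of $J$, as the null set
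$\bb Z\cup\sqrt2\,\bb Z\subseteq\bb R$ shows. The case $G=\bb R$ was solved by
D. E. Alspach and A. Matheson \cite{am}. Together with J. Rosenblatt \cite{amr},
they developed an inductive method for building projections and settled several
further cases, among them that of a discrete null set. Alspach \cite{al} then
solved the problem for $G=\bb R^2$. To our knowledge, no characterisation has been
available even for $G=\bb R^3$.

Our main result, Theorem \ref{th_main}, solves the problem for all locally compact
abelian groups, and the answer is homological. Write a closed set $E$ in the coset
ring as $E_1\cup\dots\cup E_n$, where each $E_i$ is a closed coset with finitely
many relatively open cosets removed. As a point moves in $G$, possibly to infinity,
it may approach some of the intersections $\bigcap_{i\in S}E_i$ while staying away
from the others. The sets $S$ of the first kind form a simplicial complex, which we
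call a limit nerve. We show that
\begin{quote}
\emph{the ideal with null set $E$ is complemented if and only if every limit nerve
has trivial reduced rational homology.}
\end{quote}
For $\bb Z\cup\sqrt2\,\bb Z$, the obstruction is a limit nerve consisting of two
isolated vertices.

In Section \ref{s_euc} we show that, in $\bb R^d$, the criterion says that small
cycles in $E$ bound small rational chains in $E$, uniformly in their position.
We also show that every finite simplicial complex occurs as the deciding limit
nerve of some union of subgroups. The projective plane yields six closed subgroups
of $\bb R^{12}$ such that the ideal of their union is complemented, while the ideal
of the union of any five is not. Thus a projection cannot in general be reached
through complemented ideals by adjoining the given cosets one at a time.

For non-abelian groups, complemented ideals were studied by B. Forrest \cite{f2}
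and P. J. Wood \cite{wood}. When $G$ is amenable, the ideals whose annihilator is
completely complemented are known from \cite{wood} and the work of Forrest,
E. Kaniuth, A. T. Lau and N. Spronk \cite{fkls}. Our proof applies to metrisable
groups with small invariant neighbourhoods and, for the amenable ones, identifies
all completely complemented ideals (Corollary \ref{c_main}).

The method is to split the entire \v Cech complex of the cover $(E_i)$, rather than
only the restriction map from $A(G)$. The dual of this complex is a finite direct
sum of simplicial chain complexes. The same is true when $A(G)$ is replaced by a
suitable module of operators on $A(G)$, and it is for this module that the limit
nerves appear. We borrow three devices: the usual cut-off functions of a subgroup
(compare \cite{kl}), a lifting principle of J. Lindenstrauss \cite{lin}, and a
variant of U. Haagerup's way of turning a map on $\vn(G)$ into a function on $G$
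\cite{haa}. The obstruction in degree zero, a failure of uniform separation, is
already present in \cite{am,amr}.

Finally, in Section \ref{s_bim}, we use the results of \cite{akt} to treat
$\Bim(J^\perp)$ and $\Sat(J)$ for second countable amenable groups. No homology
enters there.

\section{Preliminaries}\label{s_prel}

Let $\lambda$ be the left regular representation of a locally compact group $G$,
and let $B(G)$ be the Fourier--Stieltjes algebra \cite{eym}. We identify $A(G)^*$
with $\vn(G)$ so that $\du{\lambda_x}{u}=u(x)$. For a closed set $E\subseteq G$,
put $I(E)=\{u\in A(G):u|_E=0\}$. Its annihilator is the weak* closed span of
$\{\lambda_x:x\in E\}$.

For an operator $T$ on $A(G)$ we set $\|T\|_{\cb}=\|T^*\|_{\cb}$. If $b\in B(G)$,
the multiplication operator $m_b:u\mapsto bu$ satisfies $\|m_b\|_{\cb}\le\|b\|$.
A subspace is \emph{(completely) complemented} if it is the range of a (completely)
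bounded idempotent. If $G$ is abelian then $\vn(G)$ is commutative, so all bounded
operators on $A(G)$ and on $\vn(G)$ are completely bounded.

We shall use four standard facts. Representations of $\vn(G)$ are unital
$*$-representations, and we abbreviate $\pi(\lambda_x)$ to $\pi(x)$.

\smallskip

(F1) A weak* continuous completely bounded map $\Phi$ on $\vn(G)$ has the form
$\Phi(a)=X^*\pi(a)W$, where $\pi$ is a normal representation and
$\|X\|,\|W\|\le\|\Phi\|_{\cb}^{1/2}$. (Take the normal part of the representation
in \cite[Theorem 8.4]{pau}.)

(F2) If $\pi$ is a normal representation of $\vn(G)$ and $\sigma$ is a continuous
unitary representation of $G$, then $x\mapsto\sigma(x)\otimes\pi(x)$ extends to a
normal representation of $\vn(G)$. This is Fell's absorption principle.

(F3) A weak* continuous linear map on a von Neumann algebra is strong* continuous
on bounded sets. Indeed, it is continuous for the Mackey topology, which agrees
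with the strong* topology on bounded sets \cite{ake}.

(F4) The predual of a von Neumann algebra is complemented in its bidual
\cite[Section III.2]{tak}, and this property passes to finite direct sums and to
complemented subspaces. If a closed subspace $K$ of a Banach space $X$ has this
property and $K^\perp$ is complemented in $X^*$, then $K$ is complemented in $X$
\cite{lin}: compose the maps $X\to X^{**}\to K^{\perp\perp}=K^{**}\to K$.

\smallskip

A subset of $G$ will be called \emph{basic} if it is empty or has the form
$C\setminus(C_1\cup\dots\cup C_r)$, $r\ge0$, where $C$ is a left coset of a closed
subgroup $H$ and each $C_l\subseteq C$ is a left coset of an open subgroup of $H$.
Basic sets are closed, and the intersection of two basic sets is basic. We write
$\cl R_c(G)$ for the family of finite unions of basic sets. These are exactly the
closed members of the ring generated by all cosets in $G$ \cite{gil,sch,f1}.

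The next theorem combines \cite{wood}, which rests on \cite{ruan}, with
\cite{fkls}. For abelian groups see \cite{ros,gil,sch}.

\begin{theorem}\label{th_known}
Let $G$ be amenable and let $J\subseteq A(G)$ be a closed ideal. Then $J^\perp$ is
completely complemented in $\vn(G)$ if and only if $J$ has a bounded approximate
identity, if and only if $J=I(E)$ for some $E\in\cl R_c(G)$.
\end{theorem}

The group $G$ is a \emph{SIN group} if the family $\cl U$ of compact symmetric
conjugation invariant neighbourhoods of the identity $e$ is a neighbourhood base.
Abelian, compact and discrete groups are examples. We direct $\cl U$ by reverse
inclusion, and note that $UF=FU$ for $U\in\cl U$ and $F\subseteq G$. A SIN group and
all its closed subgroups $H$ are unimodular, so $G/H$ carries an invariant Radon
measure.

Let $[n]=\{1,\dots,n\}$. A \emph{simplicial complex} on $[n]$ is a family $\Sigma$
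of subsets of $[n]$ which contains $\emptyset$ and is closed under passing to
subsets. For $k\ge0$, let $C^k(\Sigma)$ be the space of complex functions on
$\{S\in\Sigma:|S|=k\}$, and define $d:C^k(\Sigma)\to C^{k+1}(\Sigma)$ by
\begin{equation}\label{eq_d}
(da)_S=\sum_{i\in S}\varepsilon(i,S)\,a_{S\setminus\{i\}},
\qquad \varepsilon(i,S)=(-1)^{|\{l\in S\,:\,l<i\}|}.
\end{equation}
We call $\Sigma$ \emph{acyclic} if $(C^k(\Sigma),d)$ is exact at every $k\ge1$.
Equivalently, the reduced homology groups $\widetilde H_q(\Sigma;\bb Q)$ vanish for
all $q\ge0$. A \emph{simplex} is the family of all subsets of a given set. Every
simplex, including $\{\emptyset\}$, is acyclic in this sense.

\section{Ideals and nerves}\label{s_main}

In this section, $G$ is either an arbitrary locally compact abelian group or a
metrisable SIN group. Fix basic sets $E_1,\dots,E_n$ and put
\[
E=E_1\cup\dots\cup E_n,\qquad E_S=\bigcap_{i\in S}E_i\quad(S\subseteq[n]),
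\qquad E_\emptyset=G.
\]
A simplicial complex $\Sigma$ on $[n]$ is a \emph{limit nerve} of
$(E_1,\dots,E_n)$ if there exists $V\in\cl U$ such that
\begin{equation}\label{eq_nerve}
\Big(\bigcap_{S\in\Sigma}UE_S\Big)\setminus\Big(\bigcup_{S\notin\Sigma}VE_S\Big)
\neq\emptyset\qquad\text{for every }U\in\cl U.
\end{equation}
For each $x\in G$, the simplex $\{S:x\in E_S\}$ is a limit nerve. Any others come
from points tending to infinity.

\begin{theorem}\label{th_main}
For $E$ as above, these conditions are equivalent:

(i) \ \ $I(E)$ is complemented in $A(G)$;

(ii) \ $I(E)$ is completely complemented in $A(G)$;

(iii) every limit nerve of $(E_1,\dots,E_n)$ is acyclic.
\end{theorem}

In particular, (iii) depends only on $E$. When it holds, we say that $E$ is
\emph{acyclic at infinity}. The annihilator of a completely complemented ideal is
completely complemented, so Theorems \ref{th_known} and \ref{th_main} give the
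classification.

\begin{corollary}\label{c_main}
(i) If $G$ is a locally compact abelian group, the complemented closed ideals of
$A(G)=L^1(\widehat G)$ are precisely the ideals $I(E)$, where $E\in\cl R_c(G)$ is
acyclic at infinity.

(ii) If $G$ is a metrisable amenable SIN group, the same description holds for the
completely complemented closed ideals of $A(G)$.
\end{corollary}

To prove Theorem \ref{th_main}, we first divide $\vn(G)$ into central summands on
which $G$ acts norm continuously. For a central projection $z\in\vn(G)$, let $L_z$
be the operator on $A(G)$ whose adjoint is $a\mapsto za$. If $\pi$ is a normal
representation of $\vn(G)$ on $H_\pi$, call a bounded operator $W:L^2(G)\to H_\pi$
\emph{$\pi$-continuous} if $x\mapsto\pi(x)W$ is norm continuous.

\begin{lemma}\label{l_centre}
There is a family $(z_j)$ of orthogonal central projections in $\vn(G)$, with sum
$1$, such that the directed set $\cl Z$ of its finite sums has the following
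properties.

(a) For each $z\in\cl Z$, the map $x\mapsto z\lambda_x$ is norm continuous.

(b) If $W$ is $\pi$-continuous then $\lim_{z\in\cl Z}\|\pi(1-z)W\|=0$.

(c) For each closed subgroup $H$ there is a completely bounded idempotent $P_H$ on
$A(G)$, with kernel $I(H)$, such that for every $z\in\cl Z$ we have
$P_HL_z=L_{z'}P_HL_z$ for some $z'\in\cl Z$.
\end{lemma}

\begin{proof}
For $U\in\cl U$, let $c_U$ be the average of $\lambda_x$ over $x\in U$ with respect
to Haar measure. It is a selfadjoint central contraction, $x\mapsto\lambda_xc_U$ is
norm continuous, and $c_U\to1$ strongly. If $W$ is $\pi$-continuous then
$\|W-\pi(c_U)W\|\to0$. Hence (b) holds provided that
\begin{equation}\label{eq_cu}
\lim_{z\in\cl Z}\|(1-z)c_U\|=0\quad\text{for all $U$ in some neighbourhood base.}
\end{equation}

Suppose that $G$ is abelian, and identify $A(G)$ and $\vn(G)$ with
$L^1(\widehat G)$ and $L^\infty(\widehat G)$. Since $\widehat G$ is a disjoint union
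of open $\sigma$-compact sets, it has a locally finite partition into relatively
compact Borel sets. Let the $z_j$ be their characteristic functions. Then (a) is
clear, and (\ref{eq_cu}) holds because $c_U\in C_0(\widehat G)$. Let
$\Lambda\subseteq\widehat G$ be the annihilator of $H$. Choose a Bruhat function
for $\Lambda$ \cite[Chapter 8]{rs}: a continuous $\beta\ge0$ such that
$\int_\Lambda\beta(\gamma\eta)\,d\eta=1$ for all $\gamma$, and whose support meets
$K\Lambda$ in a compact set whenever $K$ is compact. By Weil's formula,
\[
(P_Hf)(\gamma)=\beta(\gamma)\int_\Lambda f(\gamma\eta)\,d\eta
\]
defines a contractive idempotent as in (c).

Suppose now that $G$ is metrisable, and let $(U_k)_{k\ge1}\subseteq\cl U$ be a
neighbourhood base. The positive central contraction $c=\sum_k2^{-k}c_{U_k}^2$ is
injective. For $j\ge1$, let $z_j$ be its spectral projection for
$(2^{-j},2^{1-j}]$. Since $z_j\in c\vn(G)$, we have (a). Since $c_{U_k}^2\le2^kc$,
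we have (\ref{eq_cu}).

The characteristic functions of the sets $U_k$ form a separating family of trace
vectors for $\vn(G)$. Thus $\vn(G)$ has a faithful normal tracial state $\tau$, and
there is a $\tau$-preserving normal conditional expectation $\cl E_0$ onto
$\cl M=\lambda(H)''=I(H)^\perp$. Put $y_l=z_1+\dots+z_l$ and $w_l=\cl E_0(y_l)$.
The elements $w_l$ are central in $\cl M$ and increase to $1$. Let $q_l$ be the
support of $w_l$, and $q_0=0$. From $\tau(y_l(1-q_l))=\tau(w_l(1-q_l))=0$ we get
$y_l\le q_l$. Write $q_l-q_{l-1}=\sum_ip_{l,i}$, where the $p_{l,i}$ are orthogonal
central projections of $\cl M$ on each of which $w_l$ is bounded below, and set
\[
\cl E(a)=\sum_{l,i}p_{l,i}\,w_l^{-1}\cl E_0(y_la),\qquad a\in\vn(G).
\]
The $(l,i)$ term is a normal completely positive map into $p_{l,i}\cl M$ which
sends $a\in\cl M$ to $p_{l,i}a$. So $\cl E$ is a normal conditional expectation onto
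$\cl M$. As $y_kp_{l,i}=0$ for $l>k$, we have $y_k\cl E(a)=y_k\cl E(y_ka)$. The
operator $P_H$ with $P_H^*=\cl E$ therefore has kernel $I(H)$ and satisfies
$P_HL_{y_k}=L_{y_k}P_HL_{y_k}$ for all $k$. This gives (c).
\end{proof}

Fix such a family. We call a completely bounded operator $T$ on $A(G)$ \emph{tight}
if $\lim_{z\in\cl Z}\|T-L_zT\|_{\cb}=0$. The tight operators form a closed right
ideal $\cl T$ in the algebra of completely bounded operators on $A(G)$. Let
\[
\cl A=\{T\text{ completely bounded}:T\cl T\subseteq\cl T\}.
\]
This is a unital algebra. A completely bounded operator $T$ belongs to $\cl A$ if
and only if $TL_z\in\cl T$ for all $z\in\cl Z$, because $L_z\in\cl T$ and
$TT'=\lim_zTL_zT'$ for $T'\in\cl T$. In particular, $\cl A$ contains the
idempotents $P_H$. It also contains the translation operators, which commute with
every $L_z$.

\begin{lemma}\label{l_tight}
An operator $T$ on $A(G)$ is tight if and only if $T^*=X^*\pi(\cdot)W$, where $\pi$
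is a normal representation and $X,W$ are $\pi$-continuous. Moreover, $m_b\in\cl A$
for every $b\in B(G)$.
\end{lemma}

\begin{proof}
If $T^*$ has this form then $\|T-L_zT\|_{\cb}\le\|X\|\,\|\pi(1-z)W\|\to0$ by Lemma
\ref{l_centre} (b).

Conversely, if $T$ is tight, there are orthogonal projections $p_k\in\cl Z$ with
$T=\sum_kL_{p_k}T$ and $\sum_k\|L_{p_k}T\|_{\cb}<\infty$. Write
$(L_{p_k}T)^*=X_k^*\pi_k(\cdot)W_k$ as in (F1). This map is unchanged when its
argument is multiplied by $p_k$, so we may assume that $\pi_k(p_k)=1$. Then
$x\mapsto\pi_k(x)$ is norm continuous by Lemma \ref{l_centre} (a). Let
$\pi=\bigoplus_k\pi_k$, and let $X$ and $W$ be the columns $(X_k)$ and $(W_k)$. They
are $\pi$-continuous because $\sum_k(\|X_k\|^2+\|W_k\|^2)<\infty$.

Finally, let $b(x)=(\sigma(x)\xi,\eta)$, and let $T$ be tight and represented as
above. Then
\[
(m_bT)^*(\lambda_x)=b(x)T^*(\lambda_x)
=(\eta\otimes X)^*\big(\sigma(x)\otimes\pi(x)\big)(\xi\otimes W).
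\]
By (F2) and the first part, $m_bT$ is tight.
\end{proof}

The point of the next lemma is that, on tight operators, the cut-off functions
converge in norm and not merely pointwise.

\begin{lemma}\label{l_cut}
Let $F\subseteq G$ be a basic set.

(i) There is an idempotent $P_F\in\cl A$ with kernel $I(F)$.

(ii) There is a bounded net $(\phi_U)_{U\in\cl U}$ in $B(G)$ such that $\phi_U$
vanishes outside $UF$, equals $1$ on $VF$ for some $V\in\cl U$ depending on $U$, and
\[
\lim_U\|m_{\phi_U}T\|_{\cb}=0\quad\text{for every $T\in\cl T$ with range in $I(F)$.}
\]
In particular, $\|\phi_Uu\|\to0$ for every $u\in I(F)$.
\end{lemma}

\begin{proof}
The last assertion follows by taking for $T$ the tight operator $v\mapsto v(e)u$.
For $F=\emptyset$, take $P_F=0$ and $\phi_U=0$.

Let $F=H$ be a closed subgroup; only (ii) needs proof. Let $\mu$ be an invariant
measure on $G/H$ and $\sigma$ the representation of $G$ on $L^2(G/H)$. Given $U$,
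choose $U_1\in\cl U$ with $U_1^3\subseteq U$. The image $K$ of $U_1$ in $G/H$ is
compact, $H$-invariant and of positive measure. By regularity, there is $V\in\cl U$
such that $V\subseteq U_1$ and $K'=VK$ satisfies $\mu(K')\le4\mu(K)$. Put
\[
\phi_U(x)=\mu(xK\cap K')/\mu(K).
\]
This is a coefficient of $\sigma$ of norm at most $2$. It equals $1$ on $VH$ and
vanishes outside $VU_1HU_1\subseteq UH$.

Let $T\in\cl T$ have range in $I(H)$, and write $T^*=X^*\pi(\cdot)W$ as in Lemma
\ref{l_tight}. Then $X^*\pi(h)W=0$ for $h\in H$, and
\[
\epsilon_U=\sup_{y\in U}\max\{\|\pi(y)X-X\|,\|\pi(y)W-W\|\}\longrightarrow0.
\]
Choose a continuous function $f\ge0$ which equals $1$ on $U_1^2$ and vanishes
outside $U$. For $p=yH\in K'$, set
\[
W_p=\Big(\int_Hf(yh)\,dh\Big)^{-1}\int_Hf(yh)\,\pi(yh)W\,dh,
\]
and define $X_p$ in the same way. These operators depend continuously on $p$ and
lie within $\epsilon_U$ of $W$ and $X$, respectively. If $p$ and $xp$ belong to
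$K'$, then $X_{xp}^*\pi(x)W_p$ is an average of operators $X^*\pi(y_1^{-1}xy_2)W$
with $y_1\in xp$ and $y_2\in p$. Since $y_1^{-1}xy_2\in H$, we obtain
\begin{equation}\label{eq_zero}
X_{xp}^*\pi(x)W_p=0.
\end{equation}

Define $W',W'':L^2(G)\to L^2(G/H;H_\pi)$ by
\[
(W'\xi)(p)=\mu(K)^{-1/2}\chi_K(p)W\xi,\qquad
(W''\xi)(p)=\mu(K)^{-1/2}\chi_K(p)W_p\xi .
\]
Define $X',X''$ likewise, with $\chi_{K'}$ in place of $\chi_K$ and the same factor
$\mu(K)^{-1/2}$. Let $\pi'=\sigma\otimes\pi$, which is normal by (F2). By the
definition of $\phi_U$ and by (\ref{eq_zero}),
\[
X'^*\pi'(x)W'=\phi_U(x)T^*(\lambda_x),\qquad X''^*\pi'(x)W''=0\qquad(x\in G).
\]
Subtracting, we conclude that
\[
\|m_{\phi_U}T\|_{\cb}\le\|X'-X''\|\|W'\|+\|X''\|\|W'-W''\|
\le2\epsilon_U(\|W\|+\|X\|).
\]
This proves the lemma for subgroups. By translation, we obtain an idempotent $P_C$
and a net $(\phi^C_U)$ for every closed coset $C$.

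Finally, let $F=C\setminus\bigcup_lC_l$, where $C$ is a coset of $H$ and $C_l$ is a
coset of the open subgroup $H_l$ of $H$. Choose $U_0\in\cl U$ with
$U_0^2\cap H\subseteq H_l$ for all $l$. Then $U_0F\cap U_0C_l=\emptyset$. Hence
$\kappa=\prod_l(1-\phi^{C_l}_{U_0})$ equals $1$ on $U_0F$, and it vanishes on
$\bigcup_lV_0C_l$ for some $V_0\in\cl U$. In particular,
$\kappa I(F)\subseteq I(C)$. The operator $P_F=P_Cm_\kappa\in\cl A$ vanishes on
$I(F)$, and $1-P_F$ has range in $I(F)$; this gives (i). For (ii), take
$\phi_U=\kappa\,\phi^C_{U\cap V_0}$ and apply the case of $C$ to the tight operator
$m_\kappa T$.
\end{proof}

Now let $Y$ be either $A(G)$ or $\cl T$. Both are Banach $B(G)$-modules, the action
on $\cl T$ being $bT=m_bT$. For $S\subseteq[n]$, define a closed submodule $Y_S$ by
\[
Y_S=I(E_S)\qquad\text{or}\qquad Y_S=\{T\in\cl T:T(A(G))\subseteq I(E_S)\},
\]
respectively. Thus $Y_\emptyset=0$, and $Y_R\subseteq Y_S$ when $R\subseteq S$. If
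$(\phi_{S,U})_U$ is the net which Lemma \ref{l_cut} associates with $E_S$, then
\begin{equation}\label{eq_phi}
(1-\phi_{S,U})Y\subseteq Y_S,\qquad \lim_U\|\phi_{S,U}\,y\|=0\quad(y\in Y_S).
\end{equation}
Formula (\ref{eq_d}) defines bounded maps $d$, with $d^2=0$, between the spaces
\[
C^k(Y)=\bigoplus_{|S|=k}Y/Y_S,\qquad k\ge0.
\]

\begin{proposition}\label{p_cech}
(i) For each $k$, the annihilator of $\ker d\subseteq C^k(Y)$ is complemented in
$C^k(Y)^*$.

(ii) The complex $(C^k(A(G)),d)$ is exact at every $k\ge1$.

(iii) If all limit nerves are acyclic, then $(C^k(\cl T),d)$ is exact at every
$k\ge1$.
\end{proposition}

\begin{proof}
Fix an ultrafilter on $\cl U$ which contains all tails. Write $\phi_{S,U}^*$ for the
adjoint of the action of $\phi_{S,U}$ on $Y$, and let $\Pi_S$ be the point-weak*
limit of these operators along the ultrafilter. By (\ref{eq_phi}), $\Pi_S$ is a
bounded idempotent on $Y^*$ with range $Y_S^\perp$. It belongs to the algebra
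$\cl O$ of bounded operators which leave every $Y_R^\perp$ invariant.

We replace the $\Pi_S$, one at a time, by commuting idempotents $Q_S\in\cl O$ with
the same ranges. Suppose that some have been chosen, and let $e_1,\dots,e_r$ be the
atoms of the Boolean algebra which they and $1$ generate. For the next set $S$, put
$Q_S=\sum_ie_i\Pi_Se_i$. This operator lies in $\cl O$ and commutes with every
$e_i$. Since the $e_i$ leave $Y_S^\perp$ invariant, $Q_S$ has range in $Y_S^\perp$
and is the identity there.

For a family $\Sigma$ of subsets of $[n]$, let $Z_\Sigma$ be the range of
\[
Q^\Sigma=\prod_{S\in\Sigma}Q_S\prod_{S\notin\Sigma}(1-Q_S).
\]
Then $Y^*=\bigoplus_\Sigma Z_\Sigma$ and $Y_S^\perp=\bigoplus_{\Sigma\ni S}Z_\Sigma$.
As $Q_\emptyset=1$, and $(1-Q_R)Q_S=0$ for $R\subseteq S$, we have $Z_\Sigma=0$
unless $\Sigma$ is a simplicial complex. Consequently,
\[
C^k(Y)^*=\bigoplus_{|S|=k}Y_S^\perp=\bigoplus_\Sigma Z_\Sigma\otimes C^k(\Sigma)^*,
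\]
and on each summand $d^*$ is the identity of $Z_\Sigma$ tensored with the boundary
map of $\Sigma$. So the range of $d^*$ is closed and complemented. By the closed
range theorem, this range is $(\ker d)^\perp$, and $d$ has closed range. This
proves (i). It also shows that $(C^k(Y),d)$ is exact at all $k\ge1$ as soon as
$Z_\Sigma=0$ for every non-acyclic $\Sigma$. It therefore remains to prove that
$Z_\Sigma=0$ in each of two cases:

\smallskip
(A) $\Sigma$ is not a limit nerve;

(B) $Y=A(G)$ and $\Sigma$ is not a simplex.
\smallskip

Let $\zeta\in Z_\Sigma$, and list the sets outside $\Sigma$ as $S_1,\dots,S_r$.
Take arbitrary $U_1,\dots,U_r\in\cl U$ and put $\psi=\prod_l(1-\phi_{S_l,U_l})$. This
function vanishes on $\bigcup_lVE_{S_l}$ for some $V\in\cl U$. Thus
$\psi_U=\psi\prod_{S\in\Sigma}\phi_{S,U}$ vanishes outside the set displayed in
(\ref{eq_nerve}). Since $\phi_{S,U}^*\zeta=\zeta$ for $S\in\Sigma$,
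\[
\du{\zeta}{\psi y}=\du{\zeta}{\psi_Uy},\qquad y\in Y,\ U\in\cl U.
\]
In case (A), $\psi_U=0$ for some $U$. In case (B), no point $x$ satisfies
$\Sigma=\{S:x\in E_S\}$, so $\bigcap_{S\in\Sigma}E_S\subseteq\bigcup_lE_{S_l}$. By
compactness, the set in (\ref{eq_nerve}) then misses any given compact set when $U$
is small. Hence $\psi_Uy=0$ eventually for each compactly supported $y$, and such
$y$ are dense in $A(G)$. In both cases,
\[
(1-\phi_{S_1,U_1}^*)\cdots(1-\phi_{S_r,U_r}^*)\zeta=0.
\]
Take the limit in $U_r$, then in $U_{r-1}$, and so on. At each stage the factors
further to the left are weak* continuous, so we obtain
$(1-\Pi_{S_1})\cdots(1-\Pi_{S_r})\zeta=0$. Expanding the product shows that
$\zeta\in\sum_lY_{S_l}^\perp$. This space is annihilated by $Q^\Sigma$, whence
$\zeta=Q^\Sigma\zeta=0$.
\end{proof}

We can now prove Theorem \ref{th_main}. The implication (ii)$\Rightarrow$(i) is
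trivial. For (iii)$\Rightarrow$(ii), assume that every limit nerve is acyclic. Put
\[
A^k=\bigoplus_{|S|=k}A(G),\qquad P^k=\bigoplus_{|S|=k}P_{E_S},
\]
let $\delta:A^k\to A^{k+1}$ be given by (\ref{eq_d}), and let $D=P^{k+1}\delta$.
Since $\delta$ maps $\ker P^k$ into $\ker P^{k+1}$, we have $DP^k=D$ and $D^2=0$.
The operators $P^k$ and $D$ are matrices with entries in $\cl A$.

\medskip

\noindent\textbf{Step 1.} \emph{If $k\ge1$ and $T:A^l\to A^k$ is a matrix over
$\cl A$ with $DT=0$, then $P^kT=DT'$ for some matrix $T':A^l\to A^{k-1}$ over
$\cl A$.}

\smallskip

\noindent\emph{Proof.} Working column by column, we may assume that the domain is
$A(G)$, so that $T=(T_S)_{|S|=k}$. For each $j$, the operators $T_SL_{z_j}$ are
tight and define an element of $\ker d\subseteq C^k(\cl T)$, whose norm is bounded
independently of $j$. By Proposition \ref{p_cech} (iii) and the open mapping
theorem, there are $T'_{R,j}\in\cl T$, $|R|=k-1$, with
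$\sup_{R,j}\|T'_{R,j}\|_{\cb}<\infty$, such that
\[
T_SL_{z_j}-\sum_{i\in S}\varepsilon(i,S)T'_{S\setminus\{i\},j}
\quad\text{has range in }I(E_S)\qquad(|S|=k).
\]
Since $\sum_j\|L_{z_j}u\|=\|u\|$ for $u\in A(G)$, the series
$T'_R=\sum_jT'_{R,j}L_{z_j}$ converges pointwise. The adjoint of $T_R'$ is
$a\mapsto\sum_jz_j(T'_{R,j})^*(a)$, so
$\|T'_R\|_{\cb}\le\sup_j\|T'_{R,j}\|_{\cb}$. Moreover,
$T'_RL_{z_j}=T'_{R,j}L_{z_j}$ is tight, so $T'_R\in\cl A$. The column $T'=(T'_R)$
satisfies $P^k(T-\delta T')L_{z_j}=0$ for every $j$, and hence $P^kT=DT'$.

\medskip

\noindent\textbf{Step 2.} \emph{The ideal $I(E)$ is completely complemented.}

\smallskip

\noindent\emph{Proof.} By downward induction, we find matrices
$h_k:A^k\to A^{k-1}$ over $\cl A$ such that $Dh_kD=D$ on $A^{k-1}$. As $A^{n+1}=0$,
we can start with $h_{n+1}=0$. Suppose that $k\ge1$ and $h_{k+1}$ is given. The
operator $T=1-h_{k+1}D$ on $A^k$ satisfies $DT=0$. By Step 1, $P^kT=Dh_k$ for some
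$h_k$, and then $Dh_kD=P^kTD=P^kD=D$.

It follows that $1-h_1D$ is a completely bounded idempotent on $A^0=A(G)$ whose
range is $\ker D=\bigcap_iI(E_i)=I(E)$.

\medskip

For (i)$\Rightarrow$(iii), assume that $I(E)$ is complemented. Write
$C^k=C^k(A(G))$, and let $K^k$ be the kernel of $d$ on $C^k$.

\medskip

\noindent\textbf{Step 3.} \emph{For each $k\ge1$, the map $d:C^{k-1}\to K^k$ has a
bounded linear right inverse.}

\smallskip

\noindent\emph{Proof.} The map is onto by Proposition \ref{p_cech} (ii), so it
suffices to show that $K^{k-1}$ is complemented in $C^{k-1}$. For $K^0=I(E)$, this
is the hypothesis. Suppose that it holds for $K^{k-1}$. Then $K^k$ is isomorphic to
a complemented subspace of $C^{k-1}$, and hence, by Lemma \ref{l_cut} (i), to a
complemented subspace of a finite sum of copies of $A(G)$. By (F4), $K^k$ is
complemented in its bidual. Its annihilator is complemented by Proposition
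\ref{p_cech} (i), so (F4) shows that $K^k$ is complemented in $C^k$.

\medskip

\noindent\textbf{Step 4.} \emph{Fix a unit vector $\xi\in L^2(G)$. For every bounded
operator $T$ on $A(G)$, the function $b_T(x)=(T^*(\lambda_x)\xi,\lambda_x\xi)$ is
bounded and uniformly continuous on $G$.}

\smallskip

\noindent\emph{Proof.} Clearly $|b_T|\le\|T\|$. Let $(x_\alpha)$ be any net in $G$
and let $y_\alpha\to e$. The operators
$a_\alpha=\lambda_{x_\alpha}(\lambda_{y_\alpha}-1)$ tend to $0$ strongly. So do their
adjoints $\lambda_{x_\alpha}^*(\lambda_{x_\alpha y_\alpha^{-1}x_\alpha^{-1}}-1)$,
because $G$ is a SIN group. By (F3), $T^*(a_\alpha)\xi\to0$. Therefore
\[
|b_T(x_\alpha y_\alpha)-b_T(x_\alpha)|
\le\|T^*(a_\alpha)\xi\|+\|T\|\,\|a_\alpha\xi\|\longrightarrow0.
\]

\medskip

\noindent\textbf{Step 5.} \emph{Every limit nerve $\Sigma$ is acyclic.}

\smallskip

\noindent\emph{Proof.} Let $V$ be as in (\ref{eq_nerve}) and, for each $U$, choose a
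point $x_U$ in the set displayed there. The function
$\psi=\prod_{S\notin\Sigma}(1-\phi_{S,V})\in B(G)$ vanishes on $E_S$ for
$S\notin\Sigma$, and $\psi(x_U)=1$ for all $U$.

Let $k\ge1$ and let $a\in C^k(\Sigma)$ satisfy $da=0$. Put $a_S=0$ for
$S\notin\Sigma$, and consider the bounded map
\[
A(G)\to C^k,\qquad u\mapsto\big(a_S\,\psi u+I(E_S)\big)_{|S|=k}.
\]
Its range lies in $K^k$. Indeed, the coordinates of the coboundary indexed by sets
in $\Sigma$ vanish because $da=0$, and the others vanish because of the factor
$\psi$. Compose this map with the right inverse from Step 3, and lift each
coordinate to $A(G)$ by Lemma \ref{l_cut} (i). We obtain bounded operators $T_R$ on
$A(G)$, $|R|=k-1$, such that
\[
\sum_{i\in S}\varepsilon(i,S)\,T_{S\setminus\{i\}}^*(\lambda_x)
=a_S\psi(x)\lambda_x,\qquad |S|=k,\ x\in E_S.
\]
Thus the function
\[
f_S=\sum_{i\in S}\varepsilon(i,S)\,b_{T_{S\setminus\{i\}}}-a_S\psi
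\]
vanishes on $E_S$. It is uniformly continuous by Step 4. If $S\in\Sigma$ then
$x_U\in E_SU$, and so $f_S(x_U)\to0$. For $R\in\Sigma$ with $|R|=k-1$, let $a'_R$ be
the limit of $b_{T_R}(x_U)$ along our ultrafilter. Then $a'\in C^{k-1}(\Sigma)$ and
$da'=a$.

\medskip

Steps 2 and 5 establish Theorem \ref{th_main}. \qed

\begin{remark}\label{r_two}
{\rm The only non-acyclic complex on $\{1,2\}$ consists of two isolated vertices.
Hence $I(E_1\cup E_2)$ is complemented if and only if, for every $V\in\cl U$, there
is $U\in\cl U$ with $UE_1\cap UE_2\subseteq V(E_1\cap E_2)$. Compare \cite{amr} for
abelian groups.}
\end{remark}

The SIN hypothesis cannot simply be dropped. For the $ax+b$ group, $A(G)$ is a
separable dual space, so it does not contain a copy of $L^1(\bb R)$. If $H$ is the
subgroup of translations, then $A(G)/I(H)\cong L^1(\bb R)$, and thus $I(H)$ is not
complemented; see \cite{f2}.

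\begin{question}
What replaces acyclicity at infinity for an arbitrary amenable group?
\end{question}

\section{The Euclidean case}\label{s_euc}

For $G=\bb R^d$, the criterion can be stated without decomposing $E$. We use the
maximum norm and write $B(x,r)$ for the closed cube with centre $x$ and radius $r$.
A closed set $E\subseteq\bb R^d$ is \emph{uniformly locally acyclic} if, for every
$\epsilon>0$, there is $\delta\in(0,\epsilon)$ such that the map
\begin{equation}\label{eq_ula}
\widetilde H_q(E\cap B(x,\delta);\bb Q)\longrightarrow
\widetilde H_q(E\cap B(x,\epsilon);\bb Q)
\end{equation}
induced by inclusion is zero for all $x\in\bb R^d$ and all $q\ge0$.

Limit nerves can here be described by sequences. Say that $(x_k)$ \emph{determines}
$\Sigma$ if $\dist(x_k,E_S)\to0$ for $S\in\Sigma$, while
$\liminf_k\dist(x_k,E_S)>0$ for $S\notin\Sigma$. The limit nerves are exactly the
complexes determined by sequences, and every sequence has a subsequence which
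determines one.

\begin{theorem}\label{th_euc}
A closed ideal of $A(\bb R^d)\cong L^1(\bb R^d)$ is complemented if and only if it
equals $I(E)$ for a uniformly locally acyclic set $E\in\cl R_c(\bb R^d)$.
\end{theorem}

\begin{proof}
Let $E$ be the union of the basic sets $E_1,\dots,E_n$. By Corollary \ref{c_main},
we must show that $E$ is uniformly locally acyclic if and only if all limit nerves
are acyclic.

A closed subgroup of $\bb R^d$ is the direct sum of a linear subspace and a
discrete subgroup. So each $E_i$ is a union of uniformly separated parallel affine
subspaces. There is therefore $r_0>0$ such that, for $r\le r_0$ and all $x$, each
$E_i\cap B(x,r)$ is empty or a convex polytope. The nerve of these sets is
\[
\Sigma(x,r)=\{S:\dist(x,E_S)\le r\}.
\]
By the nerve theorem \cite{bjo}, $E\cap B(x,r)$ has the homology of $\Sigma(x,r)$.
Moreover, if $r<r'\le r_0$ and $\Sigma(x,r)=\Sigma(x,r')$, then the inclusion
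$E\cap B(x,r)\subseteq E\cap B(x,r')$ induces an isomorphism in homology. Indeed,
this holds for the unions of any two families of convex polytopes
$K_i\subseteq K_i'$ with the same nerve, by induction on their number, the
Mayer--Vietoris sequence and the five lemma.

Suppose that $E$ is uniformly locally acyclic, and let $(x_k)$ determine $\Sigma$.
Take $\epsilon\le r_0$ smaller than $\liminf_k\dist(x_k,E_S)$ for all
$S\notin\Sigma$, and let $\delta$ correspond to it. For large $k$ we have
$\Sigma(x_k,\delta)=\Sigma(x_k,\epsilon)=\Sigma$. The map (\ref{eq_ula}) at $x_k$ is
then both zero and an isomorphism, so $\Sigma$ is acyclic.

If $E$ is not uniformly locally acyclic, there are $\epsilon>0$, $\delta_k\to0$ and
points $x_k$ for which (\ref{eq_ula}) is non-zero in some degree. We may assume
that $(x_k)$ determines a limit nerve $\Sigma$. For a sufficiently small
$r<\min\{\epsilon,r_0\}$ and all large $k$, we have $\delta_k<r$ and
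$\Sigma(x_k,r)=\Sigma$. The non-zero map then factors through
$\widetilde H_q(\Sigma;\bb Q)$, so $\Sigma$ is not acyclic.
\end{proof}

For $d=1$, a set $E\ne\bb R$ in $\cl R_c(\bb R)$ is discrete, and the condition says
that it is uniformly discrete. This recovers the theorem of \cite{am}. In every
dimension, the ideal of a finite union of affine subspaces is complemented: a
sequence approaching several affine subspaces approaches their intersection, so all
limit nerves are simplices. For general closed subgroups, on the other hand, there
is no restriction on the complexes that occur.

\begin{theorem}\label{th_univ}
Let $\Delta$ be a simplicial complex on $[n]$ which contains all singletons and has
$r$ maximal faces. There are closed subgroups $H_1,\dots,H_n$ of $\bb R^{r+2}$ such
that, for every non-empty $M\subseteq[n]$, the ideal $I(\bigcup_{i\in M}H_i)$ is
complemented if and only if the complex $\Delta|_M=\{S\in\Delta:S\subseteq M\}$ is
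acyclic.
\end{theorem}

\begin{proof}
Index the coordinates of $\bb R^r$ by the maximal faces $F$ of $\Delta$. For
$m\in\bb Z^2$ put $\theta(m)=m_1+\sqrt2\,m_2$, and let
\[
H_i=\Big\{(y,m)\in\bb R^r\times\bb Z^2:\ \sum_Fy_F=\theta(m),\
y_F=0\text{ whenever }i\notin F\Big\}.
\]
For $S\neq\emptyset$, the group $H_S=\bigcap_{i\in S}H_i$ is given by the same
equation, together with $y_F=0$ whenever $S\not\subseteq F$. If $S\notin\Delta$, this
forces $y=0$ and $\theta(m)=0$, so $H_S=\{0\}$.

Let $(x_k)$ determine a limit nerve $\Sigma\neq\{\emptyset\}$ of $(H_1,\dots,H_n)$.
After a perturbation tending to zero, we may assume that $x_k=(y^k,m^k)$ lies in
$\bigcup_iH_i$. Passing to a subsequence, we may assume that each $|y^k_F|$ converges
in $[0,\infty]$, and that either all or none of the $m^k$ are zero. Let $\cl F$ be
the set of those $F$ for which the limit is non-zero.

A non-empty face $S\in\Delta$ belongs to $\Sigma$ if and only if $S\subseteq F$ for
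every $F\in\cl F$. Necessity is clear. For sufficiency, note that the coordinates
$y_F^k$ with $S\not\subseteq F$ tend to zero. Setting them to zero, and adding their
sum to one coordinate $y^k_{F_0}$ with $S\subseteq F_0$, gives a point of $H_S$. A set
$S\notin\Delta$ belongs to $\Sigma$ if and only if $x_k\to0$.

Thus $\Sigma$ is a simplex if $\cl F\neq\emptyset$, or if $\cl F=\emptyset$ and
$m^k=0$. In the remaining case, $\Sigma=\Delta$. This case does occur, since there
are $m^k\neq0$ with $\theta(m^k)\to0$. So the limit nerves are $\Delta$ and some
simplices. The limit nerves of $(H_i)_{i\in M}$ are their restrictions to $M$, and
Theorem \ref{th_main} applies.
\end{proof}

\begin{corollary}\label{c_six}
(i) For every $n\ge2$, there are $n$ closed subgroups of $\bb R^{n+2}$ such that the
ideal of their union is not complemented, although the ideal of the union of any
proper subfamily is.

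(ii) There are six closed subgroups of $\bb R^{12}$ such that the ideal of their
union is complemented, although the ideal of the union of any five is not.
\end{corollary}

\begin{proof}
For (i), let $\Delta$ consist of the proper subsets of $[n]$. It is a sphere, and
its restrictions to proper subsets are simplices. For (ii), let $\Delta$ be the
triangulation of the real projective plane with six vertices and ten triangles. Its
reduced rational homology vanishes, whereas its restriction to any five vertices is
a M\"obius band.
\end{proof}

\section{Complemented bimodules}\label{s_bim}

We return to the two bimodules of the Introduction. In this section, $G$ is any
second countable amenable group. Let $\cl D$ be the masa of multiplication operators
$M_f$ on $L^2(G)$, and let $T(G)$ be the predual of $\cl B(L^2(G))$, realised as a
space of functions on $G\times G$. For $b\in B(G)$, the function
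$Nb(s,t)=b(ts^{-1})$ multiplies $T(G)$, with norm at most $\|b\|$.

For a closed ideal $J$, the space $\Bim(J^\perp)$ is the weak* closed
$\cl D$-bimodule generated by $J^\perp$, and $\Sat(J)$ is the closed span of
$N(J)T(G)$. By \cite[Proposition 3.1, Theorems 3.2 and 4.3, Lemma 4.5]{akt},
\begin{equation}\label{eq_akt}
\Sat(J)^\perp=\Bim(J^\perp),\qquad \Bim(J^\perp)\cap\vn(G)=J^\perp,
\end{equation}
and $\Bim(J^\perp)$ is invariant under conjugation by the right regular
representation $\rho$. The second identity uses an approximate identity in $A(G)$,
which amenability provides.

\begin{theorem}\label{th_bim}
Let $J\subseteq A(G)$ be a closed ideal.

(i) $\Bim(J^\perp)$ is complemented in $\cl B(L^2(G))$ if and only if $J=I(E)$ for
some $E\in\cl R_c(G)$.

(ii) $\Sat(J)$ is complemented in $T(G)$ if and only if $J=I(E)$, where $E$ is a
finite union of open basic sets.
\end{theorem}

\begin{proof}
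Put $\cl V=\Bim(J^\perp)$.

(i) Let $\Phi$ be a bounded projection onto $\cl V$. Averaging the maps
$a\mapsto u^*\Phi(uav)v^*$ over pairs of unitaries $u,v\in\cl D$ with an invariant
mean, we may assume that $\Phi$ is a $\cl D$-bimodule map. It is then completely
bounded, by R. R. Smith's theorem on bimodule maps over algebras with a cyclic
vector \cite[Theorem 2.1]{smi}. Averaging $\rho_xa\rho_x^*$ over $G$ gives a
conditional expectation $\cl E$ onto $\rho(G)'=\vn(G)$ with
$\cl E(\cl V)\subseteq\cl V$. By (\ref{eq_akt}), the restriction of $\cl E\Phi$ to
$\vn(G)$ is a completely bounded projection onto $J^\perp$. Now apply Theorem
\ref{th_known}.

Conversely, if $J=I(E)$ with $E\in\cl R_c(G)$, then $J$ has a bounded approximate
identity $(u_\alpha)$. Multiplication by $Nu_\alpha$ maps $T(G)$ into $\Sat(J)$, and
converges pointwise to the identity on $\Sat(J)$. If $\Psi$ is a point-weak* cluster
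point of the adjoint maps, then $1-\Psi$ is a projection onto $\Sat(J)^\perp=\cl V$.

(ii) If $E$ is a finite union of open basic sets, then $\chi_E\in B(G)$. Since
$N(A(G))T(G)$ spans a dense subspace of $T(G)$, multiplication by $N(1-\chi_E)$ is a
projection onto $\Sat(I(E))$.

Conversely, suppose that $\Sat(J)$ is complemented. Then $\cl V$ is the range of a
weak* continuous projection. By (i), $J=I(E)$ where $E=\bigcup_iE_i$ is a finite
union of basic sets, and we may assume that no $E_i$ is covered by the others. Fix
$i$, and choose $g\in E_i$ lying in no other member. Near $g$, the set $E$ agrees
with the coset $gH$ from which $E_i$ is formed. It suffices to prove that $H$ is
open.

Choose a compact neighbourhood $K$ of $e$ such that $E$ and $gH$ agree on
$gKK^{-1}$, and let $p$ and $p'$ be the projections onto $L^2(K)$ and $L^2(gK)$. The
space $\cl V$ is the weak* closed span of the operators $M_f\lambda_x$, $x\in E$, and
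$p'\lambda_xp=0$ unless $x\in gKK^{-1}$. Therefore $p'\cl Vp=\lambda_g\,p\cl Np$, where
$\cl N$ is the von Neumann algebra generated by $\cl D$ and $\lambda(H)$. It follows
that $p\cl Np$ is the range of a weak* continuous projection on $\cl B(L^2(G))$, so
its predual embeds isomorphically in $T(G)$.

The centre of $\cl N$ contains the operators $M_f$ with $f$ constant on the right
cosets of $H$. Let $\xi\in L^2(K)$ be a unit vector, and let $\nu$ be the image on
$H\backslash G$ of the measure $|\xi(x)|^2dx$. The functional
$a\mapsto(aM_f\xi,\xi)$ on $p\cl Np$ has norm $\|f\|_{L^1(\nu)}$, so $L^1(\nu)$ embeds
in $T(G)$. If $H$ were not open, its cosets would be Haar null, and $\nu$ would be
non-atomic. This is impossible, because the separable dual space $T(G)$ contains no
copy of $L^1[0,1]$.
\end{proof}

For a second countable abelian group, complementation is thus decided for all four
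spaces. Each of them can be complemented only if $J=I(E)$ with $E\in\cl R_c(G)$.
This already suffices for $J^\perp$ and $\Bim(J^\perp)$. For $J$, the additional
requirement is that $E$ be acyclic at infinity, and for $\Sat(J)$, that its basic
pieces can be chosen open.

\end{document}
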